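\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\rin}{\rho_{\rm in}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\Large\bf Global weak solutions of the Kirchhoff equation\\ for arbitrary data of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
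\maketitle

\begin{abstract}
We prove that the hyperbolic Kirchhoff equation
$$u_{tt}-\Big(a\int_\Omega|\nabla u|^2\dif x+b\Big)\Delta u=0,\qquad a,b>0,$$
has a global weak solution for every initial datum in $H^1_0(\Omega)\times L^2(\Omega)$. The open set $\Omega$ and its dimension are arbitrary, and no smallness, extra regularity or spectral gap is assumed. The solution is weakly continuous in the energy space. It is strongly continuous at the initial time and at almost every later time, and at these times its energy is conserved up to any prescribed error. In particular, every strong solution can be continued forever as a weak solution. We also show that the weak solution is unique if and only if the datum is analytic. The results hold for the abstract equation with any nonnegative self-adjoint operator and any positive $C^1$ tension law with positive derivative.
\\[1.2ex]
\emph{AMS Subject Classification (2020)}: 35L72; 35L90; 35D30; 35A01; 35A02.
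\\[1.1ex]
\emph{Keywords}: Kirchhoff equation; energy space; global weak solution; parametric resonance; convex integration
\end{abstract}

\section{Introduction}

Let $\Omega$ be an open subset of a Euclidean space. This paper concerns the global solvability of the problem
\begin{equation}\label{K}
\left\{\begin{array}{ll}
u_{tt}-\left(a\int_\Omega|\nabla u|^2\dif x+b\right)\Delta u=0, & t>0,\ x\in\Omega,\\[1ex]
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x), & x\in\Omega,\\[1ex]
u(t,x)=0, & t\ge0,\ x\in\partial\Omega.
\end{array}\right.
\end{equation}
Here $a,b>0$, and we ask only that the energy of the data be finite:
\begin{equation}\label{data}
u_0\in H^1_0(\Omega),\qquad u_1\in L^2(\Omega).
\end{equation}

\subsection{Background}

Equation \eqref{K} goes back to Kirchhoff \cite{K}, and its abstract form was put forward by Lions \cite{L}. Our starting point is the work of Chen, Sun, Xiu and Zhang \cite{CSXZ}. They add a source $\lambda u+|u|^{p-1}u$ to \eqref{K} and find ranges of the parameters and of the data in which the strong solution stays bounded in $H^1_0\times L^2$. For a semilinear wave equation, a bound of this kind leads to a global weak solution. In \cite{CSXZ} the bound holds only on the maximal interval of the strong solution, which might be finite.

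The obstacle lies in the principal part, and it is already present without a source. The energy of \eqref{K} bounds $\int_\Omega|\nabla u|^2\dif x$, but this quantity is not weakly continuous. If approximate solutions send energy to higher and higher frequencies, their weak limit solves a wave equation with the wrong speed. The known existence theorems exclude such a transfer by an additional hypothesis.

$\bullet$ The problem is locally well posed in $H^{3/2}\times H^{1/2}$; see Arosio and Panizzi \cite{AP}.

$\bullet$ Global solutions exist for analytic data \cite{B,P75,DS}, for quasi-analytic data \cite{N}, for small data in dispersive situations \cite{GH}, and for regular data with large spectral gaps \cite{M}. For small Sobolev data on tori there are lower bounds on the lifespan; see for instance \cite{BH}.

$\bullet$ The first solutions in the energy space are due to Ghisi and Gobbino \cite{GG}. They are global, strongly continuous and conservative. The data must be very lacunary: along a sequence of frequencies, their spectral tails decay faster than any exponential.

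$\bullet$ Campos, Killip and Visan \cite{CKV} obtained global, strongly continuous solutions for all data of finite energy when the coefficient in \eqref{K} is replaced by Pohozaev's $(1\pm\int_\Omega|\nabla u|^2\dif x)^{-2}$. Their proof uses conservation laws that are special to these two models.

We also mention the recent preprint \cite{GG2}, which gives a blow-up example for a forced equation with a specially designed tension law. To our knowledge, the literature contains no weak solution of \eqref{K} for general data \eqref{data}, even locally in time, and no global weak solution for general smooth data.

\medskip
Our main contribution is a global weak solution for \emph{every} datum \eqref{data} (Theorem \ref{T1}). As a consequence, a strong solution can always be continued beyond its lifespan (Corollary \ref{C1}). We also identify the data for which the weak solution is unique (Theorem \ref{T2}).

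The statements, with comments on their scope, are in Section 2. Section 3 introduces subsolutions and constructs one for each datum. Section 4 builds the high-frequency perturbations that reduce the defect of a subsolution. The main results are proved in Section 5, and Section 6 checks their hypotheses for concrete problems.

\subsection{Notations and functional settings}

Let $H$ be a real Hilbert space with norm $\|\cdot\|$, and let $A$ be a nonnegative self-adjoint operator on $H$. Put $B=A^{1/2}$ and $V=\cD(B)$. We study
\begin{equation}\label{AK}
u''+m(\|Bu\|^2)Au=0,\qquad u(0)=u_0\in V,\quad u'(0)=u_1\in H,
\end{equation}
under the standing assumption
\begin{equation}\label{m}
m\in C^1([0,\infty)),\qquad m(0)>0,\qquad m'>0.
\end{equation}
The energy is
$$E(t)=\|u'(t)\|^2+M(\|Bu(t)\|^2),\qquad M(s)=\int_0^s m .$$
A \emph{weak solution} of \eqref{AK} on an interval starting at $0$ is a weakly continuous map $t\mapsto(u(t),u'(t))\in V\times H$ such that, for all $t$ and all $\varphi\in V$,
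$$u(t)=u_0+\int_0^tu',\qquad (u'(t),\varphi)=(u_1,\varphi)-\int_0^t m(\|Bu\|^2)\,(Bu,B\varphi).$$

For integers $n\ge0$ and $N\ge1$ we use the spectral projections
$$\Pi_n=1_{[n,n+1)}(B),\qquad P_N=1_{[0,N)}(B),\qquad Q_N=1-P_N,$$
and we call the range of $\Pi_n$ the $n$-th \emph{block}. The datum is \emph{analytic} if $\|\Pi_nu_0\|+\|\Pi_nu_1\|\le Ce^{-\alpha n}$ for some $C,\alpha>0$ and all $n$.

On the complexification of $H$, the symbol $(\cdot,\cdot)$ denotes the complex \emph{bilinear} extension of the scalar product, so that $\|z\|^2=(z,\bar z)$. We write $\Var$ for the pointwise total variation. A \emph{tolerance} is a positive nondecreasing function on $(0,\infty)$.

\section{Main results}

\subsection{Global existence in the energy space}

\begin{thm}\label{T1}
{\rm(}Global weak solutions{\rm)} Assume \eqref{m}, and let $\gamma$ be a tolerance. For every $(u_0,u_1)\in V\times H$ there are a weak solution $u$ of \eqref{AK} on $[0,\infty)$ and a null set $\cN\subset(0,\infty)$ such that:

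{\rm(i)} $(u,u')$ is strongly continuous in $V\times H$ at every $t\notin\cN$, in particular at $t=0$;

{\rm(ii)} outside $\cN$, $\|Bu\|^2$ and $\|u'\|^2$ coincide with continuous functions on $[0,\infty)$;

{\rm(iii)} $|E(t)-E(0)|\le\gamma(t)$ for all positive $t\notin\cN$, and $E(t)\le E(0)+\gamma(t)$ for all $t>0$.
\end{thm}

The tolerance can be as small as we like, for example $\gamma(t)=\eps e^{-1/t}$.

\begin{coro}\label{C1}
{\rm(}Continuation{\rm)} Assume \eqref{m}. Let $u$ be a weak solution on a bounded interval $[0,T_{\max})$ with $E(t)\le E(0)$, for instance a strong solution. For every $\eps>0$, $u$ extends to a weak solution on $[0,\infty)$ with $E(t)\le E(0)+\eps$ for all $t$.
\end{coro}

\subsection{Uniqueness and analyticity}

\begin{thm}\label{T2}
Assume \eqref{m}, and let $T_0>0$.

{\rm(1)} If the datum is analytic, \eqref{AK} has exactly one weak solution on $[0,T_0]$.

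{\rm(2)} If the datum is not analytic, then for each tolerance there are infinitely many solutions as in Theorem {\rm\ref{T1}} whose restrictions to $[0,T_0]$ are pairwise distinct.
\end{thm}

\begin{rmk}
{\rm Part (1) is essentially Bernstein's theorem \cite{B}, and we prove it only for completeness. Part (2) applies, for example, to all nonzero data in $C_c^\infty(\Omega)$; see Section 6.}
\end{rmk}

\subsection{Comments on our results}

1. \emph{Scope.} Our solutions lie in the class $L^\infty_{\rm loc}(V)\cap W^{1,\infty}_{\rm loc}(H)$ given by the energy bound. The solutions of \cite{GG,CKV}, which need special data or special tension laws, are strongly continuous at \emph{every} time. We do not obtain this, nor an exact energy equality or inequality. We do not treat the source term of \cite{CSXZ}, and we make no claim on the global existence of strong solutions.

2. \emph{Method.} We regard the wave speed as a control for the linear wave equation. A subsolution is a speed that is larger than Kirchhoff's law requires, and its defect stands for elastic energy that is still missing. There are three main steps.

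First, a subsolution is produced by a dry friction law which is unstable forward in time. We solve this law by shooting, and its dissipation bounds the variation of the speed.

Second, a non-analytic datum has high modes that are not exponentially small. A tiny oscillation of the speed amplifies them until they fill part of the defect.

Third, the amplified energy cannot in general be removed again completely. We show that the remainder is produced at a rate that depends only on the elapsed time, and we build this rate into the definition of a subsolution.

3. \emph{Earlier ideas that we use.} Passing from subsolutions to solutions by successive oscillations is the strategy of De Lellis and Sz\'ekelyhidi \cite{DLS}. Wiedemann \cite{W} used it to solve the Euler equations with arbitrary $L^2$ data. Resonant amplification by an oscillating speed comes from Colombini, De Giorgi and Spagnolo \cite{CDS}. The shooting argument is of Wa\.zewski type, and the two-sided energy estimate in Proposition \ref{sub} is a standard device for rate-independent systems \cite{MR}. The invariant \eqref{inv} is an analogue of Pohozaev's conservation law \cite{P85}.

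\section{Structure of subsolutions}

Fix the datum and put $E_0=E(0)$. The solutions that we construct will satisfy $E\le E_0+1$, hence $\|Bu\|^2\le(E_0+1)/m(0)$. We may therefore change $m$ beyond this value, and extend it to negative arguments, so that it is an increasing $C^1$ diffeomorphism of $\R$ onto $(0,\infty)$. Define $\Sigma$ and $\rin$ by
$$\Sigma(\varrho)=m^{-1}(e^{4\varrho}),\qquad \Sigma(\rin)=\|Bu_0\|^2 .$$

\subsection{The linear problem and its defects}

Replace the coefficient in \eqref{AK} by a prescribed function $e^{4\rho}$. Denote the physical time by $T$, and introduce a new time $t$ by $\mathrm{d}T=e^{-2\rho}\dif t$. Then $y=(p,r)=(Bu,\mathrm{d}u/\mathrm{d}T)$ solves
\begin{equation}\label{lin}
p'=e^{-2\rho}Br,\qquad r'=-e^{2\rho}Bp,\qquad y(0)=y_0:=(Bu_0,u_1).
\end{equation}
We recover \eqref{AK} if $\|p\|^2=\Sigma(\rho)$ almost everywhere. Throughout the construction we work with the time $t$.

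A \emph{path} is a bounded measurable real function $\rho$ on $[0,1]$ or $[0,2]$. For every path, \eqref{lin} has a unique solution in each block. The path is \emph{admissible} if the squared norms of these solutions have a sum that is bounded in time. The sum $y$ of the block solutions is then weakly continuous. Put $z=e^{\rho}p+ie^{-\rho}r$. Where $\rho$ is Lipschitz, we have in each block
\begin{equation}\label{z}
z'=-iBz+\rho'\bar z .
\end{equation}
We shall use three elementary facts.

(F1) $\|\Pi_ny(t)\|\le e^{C(n+1)|t-t'|}\|\Pi_ny(t')\|$, where $C=e^{2\sup|\rho|}$.

(F2) If $\rho_j\to\rho$ boundedly and almost everywhere, then $P_Ny_j\to P_Ny$ uniformly for each $N$.

(F3) $\|\Pi_nz(t)\|\le e^{\Var\rho}\|\Pi_nz(t')\|$, where the variation is taken between $t$ and $t'$.

\noindent The first two follow from Gronwall's lemma. The third follows from \eqref{z} for Lipschitz paths, and in general from piecewise linear interpolation and (F2).

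Fix a function
\begin{equation}\label{g}
g\in C^1([0,2]),\qquad g(0)=0,\qquad g'>0\ \text{on }(0,2],\qquad g\le1,
\end{equation}
which represents a small supply of energy. For $(t,\varrho,y)\in[0,2]\times\R\times H^2$, where $H^2=H\times H$, define the elastic and kinetic \emph{defects}
$$d=e^{2\varrho}\big(\Sigma(\varrho)-\|p\|^2\big),\qquad d^*=e^{-2\varrho}\big(E_0+g(t)-M(\Sigma(\varrho))-\|r\|^2\big),$$
and put
$$S=\tfrac12(d+d^*),\qquad X=d-d^* .$$
Let $k(\varrho)=e^{2\varrho}\Sigma'(\varrho)>0$. Then $\partial_\varrho d=2d+k$ and $\partial_\varrho d^*=-2d^*-k$, so
\begin{equation}\label{SX}
\partial_\varrho S=X,\qquad \partial_\varrho^2S=4S+2k .
\end{equation}
Along an admissible path we write $d(t)=d(t,\rho(t),y(t))$, and so on. Objects attached to a path $\tilde\rho$ or $\rho_j$ carry the same decoration. By \eqref{lin}, $e^{2\rho}(\|p\|^2)'+e^{-2\rho}(\|r\|^2)'=0$ in each block. Hence, where $\rho$ is Lipschitz,
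\begin{equation}\label{bal}
S'=\rho'X+\tfrac12e^{-2\rho}g' .
\end{equation}

The two defects are only semicontinuous under weak limits, but their difference passes to the limit.

\begin{lem}\label{weak}
Let $\rho_j$ be admissible paths that converge boundedly and pointwise to $\rho$, and let $y_j$ be uniformly bounded. Then $\rho$ is admissible, and
$$d\ge\limsup d_j,\qquad d^*\ge\limsup d_j^*$$
at every point. Moreover, $\int_JX_j\to\int_JX$ for every interval $J$. The same holds if $y_j$ is computed with $\min(B,j)$ in place of $B$.
\end{lem}

\begin{proof}
By (F2), $\rho$ is admissible and $y_j(t)\rightharpoonup y(t)$ for every $t$. This gives the inequalities. In each block with $n\ge1$,
$$(B^{-1}p,r)'=e^{-2\rho}\|r\|^2-e^{2\rho}\|p\|^2 .$$
So the contribution of $Q_Ny$ to $\int_JX$ is at most $N^{-1}\sup\|y\|^2$ in absolute value. The same bound holds for $y_j$, also with the truncated operator when $j\ge N$. The remaining terms of $X_j$ converge boundedly by (F2). Let $j\to\infty$ and then $N\to\infty$.
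\end{proof}

An admissible path on $[0,1]$ is \emph{regular} if $\rho$ and $y$ are strongly continuous, $\rho(0)=\rin$, and on every $[\tau,1]$ with $\tau>0$ the function $\rho$ is Lipschitz with a derivative of bounded variation. By (F3), a regular path stays regular if we add to it a Lipschitz function that vanishes near $0$ and has a derivative of bounded variation.

\begin{lem}\label{usc}
Let $\rho$ be regular and $\eps>0$. Every admissible path $\tilde\rho$ that is uniformly close enough to $\rho$ satisfies $\tilde d\le d+\eps$ on $[0,1]$.
\end{lem}

\begin{proof}
Since $p$ is continuous, $Q_Np\to0$ uniformly. Fix $N$ large, and use $\|\tilde p\|\ge\|P_N\tilde p\|$ and (F2).
\end{proof}

\subsection{Existence of strict subsolutions}

Let $C_0\ge1$ be the absolute constant of Lemma \ref{filter} below. Its value plays no role in this section. For bounded measurable $f$ put
$$W(t)=16C_0t^{-4},\qquad \cR f(t)=\int_0^tW(s)\exp\Big(-\int_s^tW\Big)f(s)\dif s .$$
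The kernel is positive and has integral one, so $\cR f(t)$ is an average of $f$ over $(0,t)$. Moreover,
\begin{equation}\label{R}
(\cR f)'=W(f-\cR f).
\end{equation}
A \emph{strict subsolution} is a regular path whose \emph{margin}
$$\mu=d-\cR d$$
is positive on $(0,1]$. In that case $\cR d$ increases from the value $d(0)=0$, so that $0<\mu\le d$ on $(0,1]$.

Define $\rho_-<\rin<\rho_+$ by $\Sigma(\rho_-)=-1$ and $M(\Sigma(\rho_+))=E_0+2$.

\begin{prop}\label{sub}
For every tolerance $\gamma_1$ there is a strict subsolution with values in $[\rho_-,\rho_+]$ and with $|X|\le\gamma_1$ on $(0,1]$.
\end{prop}

\begin{proof}
Put $\ell=\rho_+-\rho_-$, $c=\frac12e^{-2\rho_+}$ and $k_0=\min_{[\rho_-,\rho_+]}k$. The function $g-\cR g$ is continuous and positive on $(0,2]$. We can therefore choose a continuous nondecreasing $\eta$ on $[0,2]$, with $\eta(0)=0$, such that on $(0,2]$
\begin{equation}\label{eta}
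0<2\eta\le\gamma_1,\qquad 4\ell\eta\le k_0,\qquad 2(\ell+2)\eta<c\,(g-\cR g).
\end{equation}

\emph{Step} 1: \emph{a friction law, solved by shooting.} For $j\ge1$, couple \eqref{lin}, where $B$ is replaced by $\min(B,j)$, with
\begin{equation}\label{fric}
\rho'=j\,(|X|-\eta)_+\sgn X .
\end{equation}
This is an ordinary differential equation for $(\rho,y)$ which is Lipschitz on bounded sets. The value $\rho(0)$ is still free.

By \eqref{SX}, $f(\varrho)=S(0,\varrho,y_0)$ solves $f''=4f+2k$ with $f(\rin)=f'(\rin)=0$. Hence
$$f(\varrho)=\int_{\rin}^{\varrho}\sinh(2\varrho-2s)\,k(s)\dif s\ge0 .$$
By \eqref{bal}, it follows that $S\ge0$ along the solution, whatever $\rho(0)$ is. If $\rho>\rho_+$, then $d^*<0$, so $X=2S-2d^*>0$ and $\rho'\ge0$. If $\rho<\rho_-$, then $d<0$, so $X=2d-2S<0$ and $\rho'\le0$.

Consider the set of values $\rho(0)$ for which $\rho$ exceeds $\rho_+$ at some time in $[0,2]$, and the set of those for which it falls below $\rho_-$. These sets are open, nonempty and disjoint, so they do not cover $\R$. A value outside both gives a solution $(\rho_j,y_j)$ with $\rho_-\le\rho_j\le\rho_+$. It exists on $[0,2]$, because the equation for $y_j$ is linear with bounded coefficients.

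\emph{Step} 2: \emph{the limit $j\to\infty$.} Since $S_j\ge0$ and $\rho_j$ is bounded, both $y_j$ and $S_j$ are bounded uniformly in $j$. From \eqref{bal} and \eqref{fric},
\begin{equation}\label{diss}
S_j'\ge\eta|\rho_j'|+\tfrac12e^{-2\rho_j}g',\qquad S_j'\ge j\,(|X_j|-\eta)_+^2 .
\end{equation}
By Helly's theorem we may assume that $\rho_j\to\rho$ and $S_j\to\bar S$ at every point. The path $\rho$ has bounded variation on each $[\tau,2]$ with $\tau>0$, and $\bar S-cg$ is nondecreasing. By Lemma \ref{weak} and \eqref{diss}, $\rho$ is admissible, $S\ge\bar S\ge0$, and the set
$$\cG=\{t\in(0,2]:|X(t)|\le\eta(t)\}$$
has full measure. By (F3), $y$ is strongly continuous on $(0,2]$.

On $\cG$ we have $d,d^*\ge-\eta/2$. Let $t_n\to0$ in $\cG$, with $\rho(t_n)\to\varrho$. Since $y(t_n)\rightharpoonup y_0$,
$$\|Bu_0\|^2\le\limsup\|p(t_n)\|^2\le\Sigma(\varrho),\qquad \|u_1\|^2\le\limsup\|r(t_n)\|^2\le E_0-M(\Sigma(\varrho)).$$
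As $E_0=\|u_1\|^2+M(\|Bu_0\|^2)$ and $M$ is strictly increasing, all these inequalities are equalities. Thus
\begin{equation}\label{zero}
\rho(t)\to\rin,\qquad y(t)\to y_0,\qquad S(t)\to0\qquad\text{as }t\to0\text{ in }\cG .
\end{equation}
Since $\cG$ is dense, $y$ is strongly continuous on $[0,2]$.

\emph{Step} 3: \emph{interpolation.} We claim that for each $\eps>0$ there is $\delta(\eps)>0$ with the following property. Let $t'\le t\le t''$, with $t',t''\in\cG$ and $t''-t'\le\delta(\eps)$. Let $\|\hat y-y(t)\|\le\delta(\eps)$, and let $\varrho$ lie between $\rho(t')$ and $\rho(t'')$. Then
\begin{equation}\label{claim}
|X(t,\varrho,\hat y)|\le\eta(t)+\eps,\qquad |S(t,\varrho,\hat y)-S(s)|\le\ell\eta(t)+\eps\quad\text{for }s=t',t''.
\end{equation}

Indeed, put $f=S(t,\cdot,\hat y)$ and let $\eps'>0$ be small. By uniform continuity, if $\delta(\eps)$ is small, then for $s=t',t''$
$$|f(\rho(s))-S(s)|\le\eps',\qquad |f'(\rho(s))|\le\eta(t)+\eps' .$$
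Take any subinterval of $[\rho_-,\rho_+]$ that contains $\rho(t')$ and on which $f$ is convex. There $f$ lies above its tangent at $\rho(t')$, so $f\ge-\eps'-\ell(\eta(t)+\eps')$. By \eqref{SX} and \eqref{eta}, $f''\ge k_0/2$ on this subinterval. By continuity, $f$ is convex on all of $[\rho_-,\rho_+]$. Hence $f'(\varrho)$ lies between $f'(\rho(t'))$ and $f'(\rho(t''))$, and \eqref{claim} follows.

Now let $t_*<t^*$ belong to $\cG$. Replace $\rho$ on $[t_*,t^*]$ by its piecewise linear interpolant $\hat\rho$ at nodes $t_i\in\cG$. This does not increase the variation, and $\hat\rho\to\rho$ almost everywhere as the mesh tends to zero. By (F2) and (F3),
\begin{equation}\label{conv}
\hat y\to y\quad\text{uniformly on }[0,2].
\end{equation}

\emph{Step} 4: \emph{$S=\bar S$ on $\cG$.} Integrate \eqref{bal} along $\hat\rho$. By \eqref{claim} and \eqref{conv}, as the mesh tends to zero,
$$S(t^*)-S(t_*)\le\sum_i\eta(t_i)|\rho(t_{i+1})-\rho(t_i)|+\tfrac12\int_{t_*}^{t^*}e^{-2\rho}g'+o(1).$$
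Since $\eta$ is nondecreasing, the sum is at most $\liminf_j\int_{t_*}^{t^*}\eta|\rho_j'|$. So \eqref{diss} gives $S(t^*)-S(t_*)\le\bar S(t^*)-\bar S(t_*)$. Hence
$$0\le S(t^*)-\bar S(t^*)\le S(t_*),$$
and the right side tends to zero with $t_*$ by \eqref{zero}.

\emph{Step} 5: \emph{a regular path.} Take $\tau_0>\tau_1>\dots\to0$ in $\cG$ with $\tau_0\ge1$. Take numbers $\delta_i\le\delta(\eta(\tau_{i+1}))$ decreasing to zero. For $i=0,1,\dots$ in turn, replace the current path on $[\tau_{i+1},\tau_i]$ by an interpolant with nodes in $\cG$ and mesh at most $\delta_i$. As in \eqref{conv}, the mesh can be taken so fine that the solution changes by at most $2^{-i-1}\delta_i$. It does not change on $[0,\tau_{i+1}]$.

Let $\hat\rho$ be the limiting path, with $\hat\rho(0)=\rin$. By (F2) and \eqref{zero} it is regular on $[0,1]$, and $\|\hat y-y\|\le\delta_i$ on $[\tau_{i+1},\tau_i]$. From \eqref{claim}, Step 4 and the monotonicity of $\bar S$ we get
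$$|\hat X|\le2\eta,\qquad |\hat S-\bar S|\le(\ell+1)\eta,\qquad |\hat d-\bar S|\le(\ell+2)\eta .$$
Since $\bar S-cg$ and $\eta$ are nondecreasing,
$$\hat d-\cR\hat d\ge c\,(g-\cR g)-2(\ell+2)\eta>0 .$$
Thus $\hat\rho$ is the required strict subsolution.
\end{proof}

\section{Structure of the high-frequency perturbations}

In this section the datum is not analytic, $\rho$ is a regular path, and $\tau\in(0,1)$. On $[\tau/4,\tau/2]$ we amplify a high block. On $[\tau/2,\tau]$ we concentrate the amplified part around a single frequency. After time $\tau$ we use it to fill the defect.

The following form of Duhamel's formula will be used twice. Let $\mathsf a(t)$ be bounded real-linear operators. If $Y_0'=\mathsf aY_0$ and $\|Y'-\mathsf aY\|\le f(t)\|Y\|$, and both start from the value $Y^0$, then
\begin{equation}\label{Du}
\|Y-Y_0\|\le\big(e^{\int f}-1\big)\,e^{\int\|\mathsf a\|}\,\|Y^0\| .
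\end{equation}

\subsection{Amplification of a high block}

\begin{lem}\label{seed}
There are $c_0>0$, integers $n_j\to\infty$ and regular paths $\rho_j$ such that $\rho_j=\rho$ on $[0,\tau/4]$, $\rho_j'=\rho'$ on $[\tau/2,1]$, $\rho_j\to\rho$ and $z_j\to z$ uniformly, and
$$\|\Pi_{n_j}z_j(\tau/2)\|^2\ge c_0\,n_j^{-3/2}.$$
\end{lem}

\begin{proof}
If $n^{3/2}\|\Pi_nz(\tau/4)\|^2$ does not tend to zero, take $\rho_j=\rho$ and use (F3). Otherwise fix $N$ so large that this quantity is less than $1$ for all $n\ge N$, and fix $\eps\in(0,1/5]$.

The sequence $\|\Pi_nz(\tau/4)\|$ does not decay exponentially. Indeed, suppose that it is $O(e^{-\alpha n})$. By (F3) the same holds, with the same $\alpha$, at each time $t>0$. Then (F1), with $t$ small, shows that the datum is analytic. Hence there are arbitrarily large integers $\omega\ge N$ with
\begin{equation}\label{nonan}
\|\Pi_\omega z(\tau/4)\|^2\ge e^{-\eps\omega\tau/16}.
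\end{equation}

For $s=t-\tau/4\ge0$ put $\tilde\rho=\rho+\sigma\eps\sin(2\omega s)$ and $Z=e^{i\omega s}\Pi_\omega\tilde z$. The sign $\sigma=\pm1$ is chosen so that $\sigma\re(Z,Z)\ge0$ at $s=0$. By \eqref{z},
$$\big\|Z'-\sigma\eps\omega(1+e^{4i\omega s})\bar Z\big\|\le C_1\|Z\|,\qquad C_1=1+\sup_{[\tau/4,1]}|\rho'| .$$
Let $\eps\omega\ge4C_1$. Then $|(\|Z\|^2)'|\le5\eps\omega\|Z\|^2$. The function
$$\Phi=\sigma\re(Z,Z)-\tfrac{\eps}{2}\sin(4\omega s)\|Z\|^2$$
is nonnegative at $s=0$, is at most $2\|Z\|^2$, and satisfies
$$\Phi'\ge\big(2\eps\omega-2C_1-\tfrac52\eps^2\omega\big)\|Z\|^2\ge\eps\omega\|Z\|^2 .$$
So $\Phi\ge e^{-5}\|\Pi_\omega z(\tau/4)\|^2$ at $s=1/(\eps\omega)$, and $\Phi'\ge\eps\omega\Phi/2$ throughout. By \eqref{nonan}, $\Phi\ge e^{\eps\omega\tau/16-6}$ at $t=\tau/2$. Thus $\|\Pi_\omega\tilde z(\tau/2)\|>1$ if $\omega$ is large.

By (F3), $n^{3/2}\|\Pi_n\tilde z(t)\|^2\to0$ as $n\to\infty$, uniformly on $[\tau/4,1]$. The maximum of this quantity over $n\ge N$ is therefore continuous in $t$. It first equals $1$ at some time in $(\tau/4,\tau/2)$. From that time on, redefine $\tilde\rho$ by keeping $\tilde\rho-\rho$ constant. By (F3) the new path satisfies
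$$\sup_{[\tau/4,1]}\|Q_N\tilde z\|^2\le CN^{-1/2},\qquad \|\Pi_n\tilde z(\tau/2)\|^2\ge C^{-1}n^{-3/2}\ \text{ for some }n\ge N,$$
where $C$ depends only on the variation of $\rho$ on $[\tau/4,1]$. Since $|\tilde\rho-\rho|\le\eps$ whatever $\omega$ is, (F2) allows us to choose $\eps\le1/N$ so small that $\|P_N(\tilde z-z)\|\le1/N$. Now let $N\to\infty$.
\end{proof}

\subsection{The resonant system and a frequency filter}

From now on $s=t-\tau/2$, and $\rho_j$ are the paths of Lemma \ref{seed}. Let $\omega=\omega_j\to\infty$ be integers, and let $q=q_j:[\tau/2,1]\to\mathbb C$ have bounded variation. We often omit the index $j$. Put $N=\lceil\omega/2\rceil$ and $D=B-\omega$. Define a regular path by
\begin{equation}\label{pert}
\tilde\rho=\rho_j\ \text{ on }[0,\tau/2],\qquad \tilde\rho'=\rho'+qe^{-2i\omega s}+\bar qe^{2i\omega s}\ \text{ on }[\tau/2,1].
\end{equation}
The associated \emph{resonant system} is
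\begin{equation}\label{res}
Z'=-iDZ+q\bar Z,\qquad Z(\tau/2)=Q_Nz_j(\tau/2).
\end{equation}

\begin{lem}\label{aver}
Assume that
\begin{equation}\label{size}
\exp\int|q|=O(\omega^{3/4}),\qquad \sup|q|+\Var q=O(\omega^{3/16}).
\end{equation}
Then $\tilde\rho-\rho\to0$ and $\tilde z-P_Nz-e^{-i\omega s}Z\to0$ uniformly on $[\tau/2,1]$ as $j\to\infty$.
\end{lem}

\begin{proof}
The first assertion follows from an integration by parts. By \eqref{z}, $Y=e^{iBs}\tilde z$ solves
$$Y'=\big(\rho'e^{2iBs}+qe^{2i(B-\omega)s}+\bar qe^{2i(B+\omega)s}\big)\bar Y=:(\mathsf a+\mathsf b)Y .$$
On the range of $P_N$ we let $\mathsf a$ be the first of the three terms. On the range of $Q_N$ we let it be the second. In both cases $\mathsf b$ contains only frequencies of size at least $\omega-1$. By the spectral theorem and an integration by parts, $\mathsf c(t)=\int_{\tau/2}^t\mathsf b$ has norm $O(\omega^{-13/16})$. The function $U=(1-\mathsf c)Y$ satisfies
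$$U'=\mathsf aU+(\mathsf{ac}-\mathsf{ca}-\mathsf{cb})(1-\mathsf c)^{-1}U .$$
Since $\int(\|\mathsf a\|+\|\mathsf b\|)=O(\log\omega)$, \eqref{Du} shows that $Y$ differs from the solution $Y_0$ of $Y_0'=\mathsf aY_0$, with the same initial value, by
$$O(\omega^{-13/16}\cdot\log\omega\cdot\omega^{3/4})=o(1).$$
Finally, $e^{-iBs}Y_0=P_Nz_j+e^{-i\omega s}Z$, and $z_j\to z$ uniformly.
\end{proof}

The next lemma produces a wave whose spectral width is bounded in terms of $\tau$ alone. It is essential that the bound does not depend on $\rho$.

\begin{lem}\label{filter}
There is an absolute constant $C_0\ge1$ with the following property. Put $W_0=C_0\tau^{-4}$ and let $\delta>0$. For large $j$ one can choose $\omega\to\infty$, a function $q$ on $[\tau/2,\tau]$ satisfying \eqref{size}, and a finite set of blocks, so that the component $Z^c$ of $Z$ in these blocks satisfies
\begin{gather*}
\sup_{[\tau/2,\tau]}\|Z-Z^c\|\to0,\qquad \sup_{[\tau/2,\tau]}\|Z^c\|\le W_0\delta,\\
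\|Z^c(\tau)\|\ge\delta/20,\qquad \|DZ^c(\tau)\|\le W_0\|Z^c(\tau)\| .
\end{gather*}
\end{lem}

\begin{proof}
\emph{Step} 1: \emph{choice of $\omega$ and $q$.} Put $\nu_n=\|\Pi_nz_j(\tau/2)\|^2$, and let $n=\omega$ maximize $\nu_n(1+|n-n_j|)^{-2}$. Then
\begin{equation}\label{nu}
\nu_n\le(1+|n-\omega|)^2\nu_\omega\ \text{ for all }n,\qquad \nu_\omega\ge c_0(1+|\omega-n_j|)^2n_j^{-3/2}.
\end{equation}
Since $\nu_\omega$ is bounded, $|\omega-n_j|=O(n_j^{3/4})$. Hence $\omega\to\infty$ and $\nu_\omega^{-1}=O(\omega^{3/2})$. Since $z_j\to z$, we also have $\nu_\omega\le\|Q_Nz_j(\tau/2)\|^2\to0$. For large $j$, define $\Gamma>1$, $s_0>0$ and $q$ by
$$\Gamma=\delta\nu_\omega^{-1/2}=\Big(1+\frac{\tau}{2s_0}\Big)^4,\qquad q=\pm\frac4{s+s_0}.$$
We take the sign $+$ if the real part of $\Pi_\omega Z(\tau/2)$ has at least the norm of its imaginary part, and $-$ otherwise. Then $s_0\to0$, $\exp\int|q|=\Gamma=O(\omega^{3/4})$ and $s_0^{-1}=O(\omega^{3/16})$. So \eqref{size} holds.

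\emph{Step} 2: \emph{lower bound.} Write $Z=v+iw$ with $v,w$ real. Then
$$v'=qv+Dw,\qquad w'=-qw-Dv .$$
In the block $\omega$ we have $\|D\|\le1$. If $D$ were zero there, the larger of $v,w$ would be multiplied by $\Gamma$. Since $\tau/2\le1/2$, \eqref{Du} gives
$$\|\Pi_\omega Z(\tau)\|\ge\big(2^{-1/2}-(e^{1/2}-1)\big)\Gamma\nu_\omega^{1/2}\ge\delta/20 .$$

\emph{Step} 3: \emph{upper bounds.} Work in a block $n\ge N$ and put $l=|n-\omega|$. Up to time $s$, the norm of $Z$ grows at most by the factor $((s+s_0)/s_0)^4\le\Gamma$.

Suppose that $l\ge2$, so that $\|D^{-1}\|\le2/l$. When $s+s_0\ge16/l$ we have $|q|\le l/4$, and
$$\Psi=\|Z\|^2+2q(D^{-1}v,w)$$
lies between $\frac12\|Z\|^2$ and $\frac32\|Z\|^2$. A direct computation gives $\Psi'=2q'(D^{-1}v,w)\le(4/l)|q'|\Psi$. Over this range of times $\int|q'|\le l/4$. So $\|Z\|$ grows there at most by the factor $\sqrt{3e}<3$.

Let $Z^c$ consist of the blocks with $l\le16/s_0$. For large $j$ they all have $n\ge N$. In the other blocks the last estimate applies from $s=0$, so
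$$\|Z-Z^c\|\le3\|Q_Nz_j(\tau/2)\|\to0 .$$
For $2\le l\le16/s_0$ we use \eqref{nu} and $s_0^{-4}\le16\tau^{-4}\Gamma$ to get
$$\|\Pi_nZ\|\le3\Big(\frac{16}{ls_0}\Big)^4(1+l)\nu_\omega^{1/2}\le C\tau^{-4}\delta\,(1+l)^{-3},$$
with $C$ absolute. For $l\le1$ we have $\|\Pi_nZ\|\le2\delta$. As $\|D\|\le1+l$ in the block $n$, summation gives
$$\|Z^c\|+\|DZ^c\|\le C'\tau^{-4}\delta,$$
with $C'\ge1$ absolute. Take $C_0=20C'$.
\end{proof}

\subsection{Filling the defect on a short interval}

An interval $J=[\tau,\tau+h]\subset(0,1)$, $h>0$, is called \emph{short} if
\begin{equation}\label{short}
W(\tau+h)\,e^{-hW(\tau)}\ge\tfrac12W(\tau).
\end{equation}

\begin{prop}\label{bump}
Let $J=[\tau,\tau+h]$ be short, and let $\theta,\eps>0$. There is a regular path $\tilde\rho$, equal to $\rho$ on $[0,\tau/4]$, such that on $[0,1]$:

{\rm(i)} $|\tilde\rho-\rho|\le\eps$;

{\rm(ii)} $\tilde\mu\ge\mu-2\theta1_J-\eps$;

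{\rm(iii)} $|\tilde X-X|\le2\theta1_J+\eps$ and $|\int_0^t(\tilde X-X)|\le\eps$;

{\rm(iv)} $\int_0^1\tilde d\le\int_0^1d-\theta h/8$.
\end{prop}

\begin{proof}
Apply Lemma \ref{filter} with a small $\delta$, such that $(W_0\delta)^2<\theta$. We extend $q$ to $[\tau,1]$ in three steps. In this proof $Z$ stands for $Z^c$. It solves the equation in \eqref{res} in a space where $D$ is bounded, and so does $DZ$. Put
$$\zeta=(Z,Z),\qquad I=\|Z\wedge\bar Z\|=\big(\|Z\|^4-|\zeta|^2\big)^{1/2}.$$
The terms containing $q$ vanish in the derivative of $Z\wedge\bar Z$. Therefore
\begin{equation}\label{ids}
(\|Z\|^2)'=2\re(q\bar\zeta),\qquad \zeta'=-2i(DZ,Z)+2q\|Z\|^2,\qquad |I'|\le2\|DZ\|\,\|Z\| .
\end{equation}

\emph{Step} 1: \emph{storing energy.} Starting at time $\tau$, take $q=\pm L_1$ constant, with the sign that amplifies the larger of $\re Z(\tau)$ and $\im Z(\tau)$. Then
$$\|DZ(t)\|\le W_0e^{L_1(t-\tau)}\|Z(\tau)\| .$$
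By \eqref{short}, $W_0h\le(\log2)/16$. So Duhamel's formula gives, for $t\in J$,
$$\|Z(t)\|\ge(2^{-1/2}-W_0h)\,e^{L_1(t-\tau)}\|Z(\tau)\|\ge\tfrac12e^{L_1(t-\tau)}\|Z(\tau)\| .$$
Since $\|Z(\tau)\|\ge\delta/20$, we can choose $L_1$, independent of $j$, so that $\|Z\|^2$ reaches $\theta$ before $\tau+h/8$. From the first such time until $t_1=\tau+h/2$, take $q=0$. This keeps $\|Z\|$ and $\|DZ\|$ constant. On $[\tau,t_1]$ we thus have $\|Z\|^2\le\theta$ and $\|DZ\|\le2W_0\|Z\|$. By \eqref{ids},
\begin{equation}\label{I}
I(t_1)\le(W_0\delta)^2+2W_0\theta h .
\end{equation}

\emph{Step} 2: \emph{withdrawing it.} Write $\zeta(t_1)=\alpha|\zeta(t_1)|$ with $|\alpha|=1$. From time $t_1$ use the feedback
$$q=q_0(Z)-L_2\alpha,\qquad q_0(Z)=\frac{i(DZ,Z)}{\|Z\|^2},$$
and stop as soon as $\zeta=0$ or $\|Z\|=\delta$. By \eqref{ids}, $\zeta'=-2L_2\alpha\|Z\|^2$. So $\zeta=\alpha|\zeta|$ during this step, which lasts at most $\theta/(2L_2\delta^2)$. Moreover,
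$$\|DZ\|'\le\big(L_2+\delta^{-1}\|DZ\|\big)\|DZ\|,\qquad \|Z\|'\le\|DZ\| .$$
Put $K=2W_0\theta^{1/2}e^{\theta/\delta^2}$. If $L_2\delta>K$, the first inequality and a continuity argument give $\|DZ\|\le K$. We can therefore fix $L_2$, independent of $j$, so large that the step ends before $\tau+h$, that $\|Z\|^2\le2\theta$ during it, and that $I$ increases by at most $\delta^2$.

\emph{Step} 3: \emph{keeping the remainder from oscillating.} If Step 2 ended with $\|Z\|=\delta$, take $q=0$ until time $1$. Otherwise it ended with $\zeta=0$, hence with $\|Z\|^2=I$, and we take $q=q_0(Z)$ until time $1$. By \eqref{ids}, $\zeta$ then stays zero and $\|Z\|$ stays constant.

To bound $q$ in the second case, put $\xi=(DZ,Z)$. We have
$$(\|DZ\|^2)'=2\re\big(\bar q\,(DZ,DZ)\big),\qquad \xi'=-2i(DZ,DZ)+2q\,(DZ,\bar Z).$$
Here $(DZ,\bar Z)$ is real, $\bar\xi q$ is imaginary, and $-i\bar\xi=\bar q\|Z\|^2$. It follows that $(|\xi|^2)'=2\|Z\|^2(\|DZ\|^2)'$. Thus
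\begin{equation}\label{inv}
\|DZ\|^2-\frac{|(DZ,Z)|^2}{2\|Z\|^2}
\end{equation}
is constant. It is at least $\frac12\|DZ\|^2$, so $\|DZ\|\le\sqrt2K$.

In both cases, by \eqref{I}, there is a constant $\kappa$ such that on $[\tau+h,1]$
\begin{equation}\label{rest}
\|Z\|^2=2\kappa,\qquad |\zeta|\le\delta^2,\qquad \kappa\le W_0\theta h+(W_0^2+1)\delta^2 .
\end{equation}

\emph{Step} 4: \emph{conclusion.} On $[\tau,1]$, the norms $\|Z\|$ and $\|DZ\|$ are bounded independently of $j$, and $\|Z\|\ge\delta$ wherever a feedback is used. By \eqref{ids} and the formula for $\xi'$, which holds for any $q$, the quantities $\sup|q|$, $\Var q$ and $\sup|\zeta'|$ on $[\tau,1]$ are bounded independently of $j$. Hence \eqref{size} holds on $[\tau/2,1]$. For the same reason, the part of the solution of \eqref{res} outside $Z^c$ still tends to zero uniformly.

Let $\tilde\rho$ be the path \eqref{pert}. Lemma \ref{aver} gives (i) for large $j$, and also
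$$\tilde z=P_Nz+e^{-i\omega s}Z+o(1)\quad\text{on }[\tau/2,1].$$
The two main terms belong to different blocks, and $P_Nz\to z$ uniformly. Recall that $e^{2\rho}\|p\|^2=\|\re z\|^2$ and $e^{-2\rho}\|r\|^2=\|\im z\|^2$. We obtain, uniformly on $[0,1]$,
$$X-\tilde X=\chi+o(1),\qquad d-\tilde d=\beta+o(1).$$
Here $\chi=\beta=0$ before $\tau/2$, and afterwards
$$\chi=\re(e^{-2i\omega s}\zeta),\qquad \beta=\tfrac12\big(\|Z\|^2+\chi\big)\ge0 .$$

Both $|\chi|$ and $\beta$ are at most $(W_0\delta)^2$ before $J$, and at most $2\theta$ on $J$. After $J$ we have $|\chi|\le\delta^2$ and $|\beta-\kappa|\le\delta^2$. The integral of $\chi$ over any subinterval of $J$ is $O(1/\omega)$. This proves (iii) for small $\delta$ and large $j$. Since $\|Z\|^2=\theta$ on $[\tau+h/8,\tau+h/2]$, we have $\int_J\beta\ge\theta h/6$ for large $j$. This proves (iv).

Finally, by \eqref{short} and \eqref{rest}, for small $\delta$,
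$$\cR\beta(\tau+h)\ge\tfrac12W(\tau)\int_J\beta\ge\tfrac43W_0\theta h\ge\kappa .$$
By \eqref{R}, $\cR\beta\ge\kappa-\delta^2$ on $[\tau+h,1]$. As $\cR\beta\ge0$ everywhere,
$$\beta-\cR\beta\le2\theta1_J+(W_0^2+2)\delta^2\quad\text{on }[0,1].$$
Since $\tilde\mu=\mu-(\beta-\cR\beta)+o(1)$, we get (ii) by taking first $\delta$ small and then $j$ large.
\end{proof}

\section{Proofs of main results}

\subsection{Analytic data}

In this subsection $t$ is the physical time.\\[0.4em]
{\bf Proof of Theorem \ref{T2} (1).} Let $u,\tilde u$ be solutions for which $Au$, $Bu'$, $A\tilde u$, $B\tilde u'$ are bounded. Then $m(\|Bu\|^2)$ is Lipschitz in time, and $w=u-\tilde u$ satisfies $\|w''+m(\|Bu\|^2)Aw\|\le C\|Bw\|$. By Gronwall's lemma,
\begin{equation}\label{stab}
\|w'(t)\|+\|Bw(t)\|\le C\big(\|w'(0)\|+\|Bw(0)\|\big).
\end{equation}

With the data $P_Nu_0$, $P_Nu_1$, problem \eqref{AK} is an ordinary differential equation with conserved energy. So it has a global solution $u$. Put
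$$e_n=\|\Pi_nu'\|^2+m(\|Bu\|^2)\|\Pi_nBu\|^2,\qquad \phi(t)=\int_0^t\big|(\log m(\|Bu\|^2))'\big| .$$
With constants independent of $N$ and some $\alpha>0$,
$$\sum_ne_n\le C,\qquad e_n\le Ce^{\phi-\alpha n},\qquad \phi'\le C\sum_n(n+1)e_n .$$
Splitting the last sum at $n=\phi/\alpha$ gives $\phi'\le C(1+\phi)$. So $e_n\le C(T_0)e^{-\alpha n}$ on $[0,T_0]$, for every $T_0$. By \eqref{stab}, these solutions converge as $N\to\infty$ to a global strong solution $u$. It conserves the energy and is analytic at each time.

Let $\tilde u$ be any weak solution with the same datum. By weak continuity there is a largest $t_0\le T_0$ such that $(\tilde u,\tilde u')=(u,u')$ on $[0,t_0]$. Suppose that $t_0<T_0$. The coefficient $m(\|B\tilde u\|^2)$ is bounded, and the state at time $t_0$ is analytic. As in (F1), $A\tilde u$ and $B\tilde u'$ stay bounded for a short time after $t_0$. Then \eqref{stab} contradicts the maximality of $t_0$. \hfill$\Box$

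\subsection{Reduction of the defect}

Each use of Proposition \ref{bump} adds an oscillation to $X$, and $X$ will be the error in the energy. To keep the sum of these oscillations small, we use many perturbations of small height. We place them only where the accumulated error is still small.

\begin{prop}\label{stage}
Suppose that the datum is not analytic. Let $\rho$ be a strict subsolution, $\gamma_1$ a tolerance and $\eps>0$. There is a strict subsolution $\tilde\rho$ with
$$|\tilde\rho-\rho|\le\eps,\qquad |\tilde X-X|\le\gamma_1\ \text{ on }(0,1],\qquad \int_0^1\tilde d\le3\eps .$$
\end{prop}

\begin{proof}
Choose $t_0\in(0,1)$ with $d\le\eps$ on $[0,t_0]$. Let $0<\lambda\le\min\{\eps,\gamma_1(t_0/4)\}$ be so small that $|\tilde\rho-\rho|\le\lambda$ implies $\tilde d\le d+\eps$ (Lemma \ref{usc}). Then take $0<\theta<\lambda/8$ with
\begin{equation}\label{theta}
8\theta\Big(1+32\int_0^1d\Big)\le\lambda^3 .
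\end{equation}
Let $\mathcal F$ be the set of strict subsolutions $\tilde\rho$ that equal $\rho$ on $[0,t_0/4]$ and satisfy
\begin{equation}\label{F}
\max|\tilde\rho-\rho|<\lambda,\qquad \max|\tilde X-X|<\lambda,\qquad \int_0^1(\tilde X-X)^2<\theta+32\theta\int_0^1(d-\tilde d).
\end{equation}
This set contains $\rho$, and $\tilde d\ge0$ for all its members. Choose $\tilde\rho\in\mathcal F$ for which $\int_0^1\tilde d$ exceeds its infimum over $\mathcal F$ by less than $\theta\lambda/32$. We claim that the open set
$$U=\{t\in(t_0,1):\ \tilde\mu>3\theta,\ |\tilde X-X|<\lambda/2\}$$
has measure less than $\lambda/2$.

If not, $U$ contains finitely many disjoint short intervals of total length at least $\lambda/4$. Let $J$ be one of them and $h$ its length. Apply Proposition \ref{bump} to $\tilde\rho$ and $J$, with height $\theta$ and a small error $\eps'$. We check that the new path belongs to $\mathcal F$.

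The margin is unchanged on $(0,t_0/4]$. On $[t_0/4,1]$ it stays positive by (ii), because $\tilde\mu-2\theta1_J$ has a positive lower bound there. The first two inequalities in \eqref{F} persist by (i) and (iii). The change in $\tilde X$ is bounded and has a primitive of size at most $\eps'$. So its integral against the continuous function $\tilde X-X$ tends to zero with $\eps'$. Hence the left side of the third inequality grows by at most $4\theta^2h+o(1)$. By (iv), its right side grows by at least $4\theta^2h$.

Thus the new path is in $\mathcal F$ if $\eps'$ is small. The other intervals are compact and disjoint from $J$, so they still lie in the set $U$ of the new path. Treating them in turn, we lower $\int_0^1\tilde d$ by at least $\theta\lambda/32$ within $\mathcal F$. This contradicts the choice of $\tilde\rho$ and proves the claim.

By \eqref{theta}, \eqref{F} and Chebyshev's inequality, the set where $|\tilde X-X|\ge\lambda/2$ has measure at most $\lambda/2$. So $\tilde\mu\le\lambda$ on $(t_0,1)$, except on a set of measure at most $\lambda$. Since $0<\tilde\mu\le\tilde d\le d+\eps$, we get $\int_{t_0}^1\tilde\mu\le C\lambda$, where $C=1+\eps+\max d$. On $[0,t_0]$ we have $\tilde d\le2\eps$. For $t\ge t_0$, \eqref{R} gives
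$$\tilde d(t)=\tilde\mu(t)+\cR\tilde d(t_0)+\int_{t_0}^tW\tilde\mu\le\tilde\mu(t)+2\eps+CW(t_0)\lambda .$$
Hence $\int_0^1\tilde d\le3\eps$ if $\lambda$ was chosen small enough.
\end{proof}

\subsection{Arbitrary data}

{\bf Proof of Theorem \ref{T1}.} For analytic data we use the solution of Section 5.1. So let the datum be non-analytic. We may assume that $\gamma\le1$.

\emph{Step} 1: \emph{a path without defect.} Put $c_1=e^{-2\rho_+-2}$ and $\gamma_0(t)=\gamma(c_1t)$. Choose
$$g(t)=\tfrac14\int_0^t(t-s)\gamma_0(s)\dif s .$$
This function satisfies \eqref{g} and $g\le\gamma_0/2$. Proposition \ref{sub} gives a strict subsolution $\rho_1$ with $|X_1|\le c_1\gamma_0/4$. Proposition \ref{stage} then gives strict subsolutions $\rho_2,\rho_3,\dots$ with
$$|\rho_{n+1}-\rho_n|\le\eps_n,\qquad |X_{n+1}-X_n|\le2^{-n-2}c_1\gamma_0,\qquad \int_0^1d_{n+1}\le3\eps_n .$$
Here $\eps_1\le1/2$ and $\eps_{n+1}\le\eps_n/2$. Moreover, $\eps_n$ is chosen after $\rho_n$, so small that every admissible path within $2\eps_n$ of $\rho_n$ has defect at most $d_n+1/n$ (Lemma \ref{usc}).

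The functions $\rho_n$ and $X_n$ converge uniformly to continuous functions $\rho$ and $\bar X$, with
$$|\rho-\rho_n|\le2\eps_n,\qquad \rho\le\rho_++1,\qquad |\bar X|\le c_1\gamma_0/2 .$$
Since $d_n\ge0$ and $d_n^*=d_n-X_n\ge-X_n$, the solutions $y_n$ are uniformly bounded. By Lemma \ref{weak}, $\rho$ is admissible, $d\ge0$ and $d^*\ge-\bar X$ everywhere, and $X=\bar X$ almost everywhere. On the other hand,
$$\int_0^1d\le\int_0^1d_n+\frac1n\to0 .$$
So $d=0$ and $d^*=-\bar X$ almost everywhere. In other words,
\begin{equation}\label{final}
\|p\|^2\le\Sigma(\rho),\qquad \|r\|^2\le E_0+g+e^{2\rho}\bar X-M(\Sigma(\rho))
\end{equation}
on $[0,1]$, and both are equalities at $t=0$ and at almost every $t$. The right sides are continuous and $y$ is weakly continuous. Hence $y$ is strongly continuous at each point where both equalities hold.

\emph{Step} 2: \emph{return to physical time.} The map $T(t)=\int_0^te^{-2\rho}$ is a $C^1$ diffeomorphism, and $T(t)\ge c_1t$. Regard $\rho,p,r$ as functions of $T$, and put $u(T)=u_0+\int_0^Tr$. By \eqref{lin}, in each block $Bu=p$ and $\mathrm{d}r/\mathrm{d}T=-e^{4\rho}Bp$. By \eqref{final}, $e^{4\rho}=m(\|Bu\|^2)$ almost everywhere. Summing over the blocks, we see that $u$ is a weak solution on $[0,T(1)]$.

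Let $\cN$ be the set of physical times at which one of the inequalities \eqref{final} is strict. Then (i) and (ii) hold. So does (iii), because
$$|g(t)+e^{2\rho(t)}\bar X(t)|\le\gamma_0(t)\le\gamma(T(t)).$$

\emph{Step} 3: \emph{globalization.} Choose $T_1\in(T(1/2),T(1))$ outside $\cN$. The energy bound gives $e^{4\rho}\le m((E_0+1)/m(0))$, so
$$T_1\ge\tfrac12\,m\big((E_0+1)/m(0)\big)^{-1/2}.$$
Restart at $T_1$ from the state $(u(T_1),u'(T_1))$, and continue in the same way. If an analytic state occurs at a restart, use Section 5.1 from then on.

In the $i$-th application, $i\ge1$, use the tolerance $2^{-i}\gamma$, with time counted from the beginning of that application. Since $\gamma$ is nondecreasing, the errors accumulated up to a time $T$ add up to at most $\gamma(T)$. In particular, the energy never exceeds $E(0)+1$. So the lengths of the intervals are bounded below, and the modification of $m$ is never felt. At each junction, equality holds in \eqref{final} for both adjacent pieces. Hence (i) and (ii) hold on $[0,\infty)$. \hfill$\Box$\\[0.6em]
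{\bf Proof of Corollary \ref{C1}.} The pair $(u,u')$ is bounded in $V\times H$, and its component in each block is Lipschitz in time. So it has a weak limit at $T_{\max}$, whose energy is at most $E(0)$. Apply Theorem \ref{T1} to this state with $\gamma=\eps$. \hfill$\Box$\\[0.6em]
{\bf Proof of Theorem \ref{T2} (2).} In the first application of Step 1 above, keep $\rho_1$ fixed and let $\eps_1\to0$. We obtain global solutions whose paths $\rho$ converge uniformly to $\rho_1$. Choose $t_1\in(0,1/2)$ so that $T(t_1)\le T_0$ for all these paths.

The restriction of such a solution to $[0,T_0]$ determines its path on $[0,t_1]$. Indeed, $e^{4\rho}=m(\|Bu\|^2)$ almost everywhere, and $\mathrm{d}t=e^{2\rho}\dif T$. If there were only finitely many restrictions, one of the paths would equal $\rho_1$ on $[0,t_1]$. This is impossible, since $d=0$ almost everywhere while $d_1>0$ on $(0,1]$. \hfill$\Box$

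\section{Compatibility of the assumptions for main theorems}

We finally check that the abstract results cover problem \eqref{K}, and that both cases of Theorem \ref{T2} occur.

\begin{prop}
Let $\Omega$ be a nonempty open subset of a Euclidean space, and let $a,b>0$.

{\rm(1)} Theorem {\rm\ref{T1}}, Corollary {\rm\ref{C1}} and Theorem {\rm\ref{T2}} apply to \eqref{K} with data \eqref{data}.

{\rm(2)} Analytic data are dense in $H_0^1(\Omega)\times L^2(\Omega)$.

{\rm(3)} No nonzero datum with compact support in $\Omega$ is analytic.
\end{prop}

\begin{proof}
(1) Let $H=L^2(\Omega)$, and let $A$ be the operator associated with the form $\int_\Omega|\nabla u|^2\dif x$ on $H^1_0(\Omega)$. Then $V=H^1_0(\Omega)$ and $\|Bu\|=\|\nabla u\|_{L^2}$. The function $m(s)=as+b$ satisfies \eqref{m}.

(2) The data $(P_Nu_0,P_Nu_1)$ are analytic and converge to $(u_0,u_1)$.

(3) If $\|\Pi_nf\|\le Ce^{-\alpha n}$, then $(x,s)\mapsto(\cosh(sB)f)(x)$ is harmonic in $\Omega\times(-\alpha,\alpha)$. So $f$ is real analytic in $\Omega$. If it has compact support, it vanishes.
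\end{proof}

Other choices of $A$ give the same three results for Neumann conditions, for periodic conditions, and on complete Riemannian manifolds.

\end{document}
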